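\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black]{hyperref}

\newtheorem{MAINtheorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
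\newcommand{\cT}{\mathcal{T}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[A nonlinear fast dynamo]{A nonlinear fast dynamo and the zeroth law of magnetohydrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smooth, time-independent force on $\TT^3$ under which the full incompressible MHD equations sustain a bounded, mean-free magnetic field for every small magnetic diffusivity $\eps$. The viscosity is fixed. Both the magnetic energy and the Ohmic dissipation stay above a positive constant, for all times and uniformly as $\eps\to0$. The field is regenerated by a flow at scale $\sqrt\eps$, which is driven by the Lorentz force and draws its energy from a large-scale shear. The proof produces a nondegenerate periodic orbit of a cell problem, starting from an explicit nonlinear map, and lifts it to an exact solution. We also show that the force $(\cos x_3,0,0)$ has bounded steady states whose viscous and Ohmic dissipation remain of order one as viscosity and diffusivity vanish together. These states carry a mean magnetic field of size $\sqrt\eps$.
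\end{abstract}

\maketitle
\tableofcontents

\section{The nonlinear fast dynamo problem}

Stars and galaxies keep their magnetic fields because the motion of a conducting fluid replaces the energy that is lost as Ohmic heat. Once the field is strong enough to act on the fluid, this balance is described by the equations of \emph{magnetohydrodynamics}
\begin{equation}\label{MHD}\tag{MHD}
\begin{cases}
\partial_t u+u\cdot\nabla u-B\cdot\nabla B+\nabla p=\nu\Delta u+f,\\
\partial_t B+u\cdot\nabla B-B\cdot\nabla u=\eps\Delta B,\\
\nabla\cdot u=\nabla\cdot B=0,
\end{cases}
\qquad (t,x)\in\RR\times\TT^3,
\end{equation}
where $\TT=\RR/2\pi\ZZ$. Here $\nu>0$ is the viscosity and $\eps>0$ is the magnetic diffusivity. The mechanical force $f$ is the only source of energy. The mean of $B$ is conserved, and one speaks of a dynamo when a field of mean zero is kept from decaying.

The fast dynamo problem of Zeldovich and Sakharov \cite[Problem 1994-28]{Arnold} asks whether magnetic energy can be produced at a rate independent of $\eps$. In its kinematic form $u$ is prescribed, and the rate is that of an exponential growth. Coti Zelati, Sorella and Villringer solved this problem with a Lipschitz flow on $\RR^3$ in \cite{CSV1}, and with smooth flows on $\TT^3$ in \cite{CSV3}.

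In the full system the growth has to stop. Since
\[
\frac12\frac{\dd}{\dd t}\|B\|_{L^2}^2=\int_{\TT^3}(B\cdot\nabla u)\cdot B\,\dd x-\eps\|\nabla B\|_{L^2}^2,
\]
the mean production of magnetic energy in a permanent regime equals the mean Ohmic dissipation. The nonlinear form of the problem is therefore the following. Can one smooth force maintain a mean-free field whose energy and Ohmic dissipation are both of order one as $\eps\to0$? We show that it can.

\begin{MAINtheorem}\label{thm:main}
For every $\nu>0$ there exist a mean-free trigonometric polynomial $f=(f_1(x_3),f_2(x_3),0)$ and constants $\eps_0,c_0,C_0>0$ such that, for every $\eps\in(0,\eps_0]$, system \eqref{MHD} has a smooth time-periodic solution with $\int_{\TT^3}B^\eps\,\dd x=0$ and
\begin{equation}\label{eq:main}
\|u^\eps(t)\|_{W^{1,\infty}}+\|B^\eps(t)\|_{L^\infty}\le C_0,\qquad
\|B^\eps(t)\|_{L^2}^2\ge c_0,\qquad
\eps\|\nabla B^\eps(t)\|_{L^2}^2\ge c_0
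\end{equation}
for all $t\in\RR$. The same holds for every smooth mean-free force of this form which is close enough to $f$ in $H^2$.
\end{MAINtheorem}

The whole magnetic energy is thus dissipated and rebuilt in a time independent of $\eps$. A lower bound on the dissipation that survives the ideal limit is known in turbulence as the \emph{zeroth law}. Our second result gives such a bound when the viscosity vanishes as well, still with one fixed force.

\begin{MAINtheorem}\label{thm:zeroth}
Let $f=(\cos x_3,0,0)$. There exist $\eps_0,c_0,C_0>0$ such that, for every $\nu=\eps\in(0,\eps_0]$, system \eqref{MHD} has a smooth steady solution with
\[
\|u^\eps\|_{L^\infty}+\|B^\eps\|_{L^\infty}\le C_0,\qquad \Big|\int_{\TT^3}B^\eps\,\dd x\Big|\le C_0\sqrt\eps,
\]
and
\[
\|B^\eps\|_{L^2}^2\ge c_0,\qquad \nu\|\nabla u^\eps\|_{L^2}^2\ge c_0,\qquad \eps\|\nabla B^\eps\|_{L^2}^2\ge c_0 .
\]
\end{MAINtheorem}

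\begin{remark}
Both theorems concern particular solutions. We do not claim that these are stable, or that they grow from infinitesimal seeds. The solutions of Theorem \ref{thm:zeroth} are planar and need their small mean field, so they are not dynamos. We do not know whether Theorem \ref{thm:zeroth} holds with $\int B^\eps=0$. In both theorems the mean velocity is nonzero; in the frame that moves with it, the force is a travelling wave.
\end{remark}

Theorem \ref{thm:main} rests on a property of shear flows $U=(a(x_3),1)$, with $a:\TT\to\RR^2$. For $\sigma\in\NN$ set
\[
G_a=\operatorname{diag}(1,1,0)+(-a,\sigma)\otimes(-a,\sigma),
\]
and consider the \emph{cell problem} for mean-free, divergence-free fields $b(z,\theta)$ and $v(z,\theta)$:
\begin{equation}\label{eq:cell}
\begin{cases}
\partial_z b+v\cdot\nabla b-b\cdot\nabla v=\eta\,\nabla\cdot G_{a(z)}\nabla b,\\
-\nabla\cdot G_{a(z)}\nabla v+G_{a(z)}\nabla p=b\cdot\nabla b,
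\end{cases}
\qquad\theta\in\TT^3 .
\end{equation}
Here $\nabla=\nabla_\theta$, and $z$ plays the role of time. Let $\cH$ be the space of real, mean-free, divergence-free fields in $H^6(\TT^3)$, and let $\tau_\xi b=b(\cdot+\xi)$.

\begin{definition}[Self-sustaining shear]\label{def:self}
Let $\cP$ be a $C^1$ map from an open subset of $\cH$ into $\cH\cap H^7$ which commutes with translations. A field $b$ is a \emph{relative fixed point} of $\cP$ if $\tau_\xi\cP(b)=b$ for some $\xi\in\RR^3$. The compact operator $L=\tau_\xi D\cP(b)$ then fixes $\partial_1b,\partial_2b,\partial_3b$. We call $b$ \emph{nondegenerate} if these fields are linearly independent and the eigenvalue $1$ of $L$ has algebraic multiplicity three.

A profile $a\in C^\infty(\TT;\RR^2)$ with rational mean is \emph{self-sustaining} if, for some $\sigma\in\NN$ and $\eta>0$, the period map $b(0)\mapsto b(2\pi)$ of \eqref{eq:cell} has a nondegenerate relative fixed point.
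\end{definition}

\subsection{Kinematic dynamos, saturation and anomalous dissipation}
The construction in \cite{CSV1} uses the flows $\sqrt\eps\,v(x/\sqrt\eps)$. They are uniformly Lipschitz, and they turn a dynamo at unit diffusivity into a dynamo at diffusivity $\eps$ with the same growth rate. One copy is placed in space for each scale. Further kinematic fast dynamos were found in \cite{CSV2,Niebel,Rowan}, before the smooth autonomous case was settled in \cite{CSV3}. Our solutions contain a flow with the scaling of \cite{CSV1}. It is not built into the data of the problem: the equations produce it at the scale that each $\eps$ requires.

For the full system, kinematic growth is known to give nonlinear instability in several settings \cite{GV,NV}. These results concern the departure from the non-magnetic state, and do not bound the dissipation in the regime that follows. That regime has been studied numerically, in \cite{Alexakis} for viscous flows with small $\eps$. Evidence for the zeroth law of MHD is given in \cite{MP,LBG}.

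For the Navier--Stokes equations, Bru\`e and De Lellis \cite{BD} obtained anomalous dissipation on a finite time interval, with viscosity-dependent forces bounded in H\"older spaces. Cheskidov \cite{Cheskidov} obtained it for long-time averages, with time-periodic forces converging in $L^2$. The question for a smooth force independent of the viscosity is stated, for instance, in \cite{Kumar}. Theorems \ref{thm:main} and \ref{thm:zeroth} answer its counterpart for \eqref{MHD}. We know of no earlier example in the literature of a permanent MHD regime with these properties.

\subsection{A flow driven by its own field}
The laminar response to our force is a shear flow, which is planar in a moving frame. By Zeldovich's theorem \cite{Zeldovich} it is not a dynamo. The dynamo of Theorem \ref{thm:main} is subcritical, like those computed in \cite{ROPC,Herault}: the field itself drives the motion that regenerates it.

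At scale $\sqrt\eps$ viscosity dominates inertia, so the velocity is the Stokes flow of the Lorentz force. A fluid element carried by $U$ is deformed periodically, and $G_a^{-1}$ is the Euclidean metric in coordinates attached to that element. This is the meaning of \eqref{eq:cell}. For constant $a$ it is a resistive version of Moffatt's magnetic relaxation \cite{Moffatt}, and the energy decays. When $a$ varies, the shear can do work on the field.

The key observation is that a strong deformation makes $G_a$ nearly proportional to a rank-one matrix $n\otimes n$. The Stokes operator is then nearly singular on wave vectors orthogonal to $n$, and $v$ becomes a shear flow along $n$. A slight tilt of $n$ sets the sign and strength of this flow. By choosing $a(z)$ we can therefore apply a sequence of small-scale shears in directions of our choice. Their profiles, however, are dictated by the magnetic field. Besides its main Fourier mode, the field must carry weak modes that determine the next shears, and these must be regenerated too.

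\subsection{Notation}
We write $y_\perp=(y_1,y_2)$ for $y\in\RR^3$, and identify $\RR^2$ with the horizontal plane. The average in $\theta$ is $\av{\cdot}$, the average in $\theta_\perp$ is $\Pi$, and $\av{\cdot}_j$ is the average in the two variables other than $\theta_j$. The Fourier variables dual to $z$ and $\theta$ are $m\in\ZZ$ and $k\in\ZZ^3$. The $H^s$ norm is $\|\cdot\|_s$, and $(\nabla\cdot\tau)_i=\sum_j\partial_j\tau_{ji}$ for a matrix field $\tau$. A dot denotes a first variation, and $J_n$ is the Bessel function of order $n$.

\subsection{Strategy of the proof}\

\medskip
\emph{A pulsed model.} In Section \ref{sec:pulsed} we compose heat semigroups with ideal shears whose profiles are read from the field. Alternating motion and diffusion is an idea of Backus \cite{Backus} and of Bayly and Childress \cite{BC}, and the use of one vertical Fourier mode goes back to Roberts \cite{Roberts}. In a limit of strong diffusion our map reduces to explicit formulas, and we find a nondegenerate fixed point.

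\medskip
\emph{From pulses to a smooth shear.} In Section \ref{sec:shear} we approximate the pulsed map by period maps of \eqref{eq:cell}. Besides the observation above, this uses rapid switching between finitely many values of $a$, as for relaxed controls \cite{Warga}. It follows that self-sustaining shears exist.

\medskip
\emph{Exact solutions.} In Section \ref{sec:lift} we write \eqref{MHD} as a system for functions of $(z,\theta)\in\TT^4$, with a small parameter $h\sim\sqrt\eps$. Because the fluid crosses the planes $x_3=\text{const}$, the slow variable $z=x_3$ acts as a time, and at $h=0$ we recover \eqref{eq:cell}. The profile $a$ is one of the unknowns, which allows the force to stay fixed. The linearization is invertible uniformly in $h$, and this gives Theorem \ref{thm:main}. In Section \ref{sec:zeroth} the same scheme, applied to parametrically excited Alfv\'en waves, gives Theorem \ref{thm:zeroth}.

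\section{A pulsed nonlinear dynamo}\label{sec:pulsed}

For $j\in\{1,2\}$ and $b\in\cH$, let $\varphi_j[b]$ be the mean-free function of $\theta_j$ with
\[
\varphi_j[b]'=\av{b_j^2}_j-\av{b_j^2}.
\]
For $d\in\RR^3$ orthogonal to $e_j$, define
\begin{equation}\label{eq:S}
(S_{j,d}b)(\theta)=(b+\varphi' b_j\,d)\big(\theta-\varphi(\theta_j)d\big),\qquad \varphi=\varphi_j[b].
\end{equation}
This is the time-one map of $\partial_tb+v\cdot\nabla b=b\cdot\nabla v$ with $v=\varphi_j[b]d$. Indeed, $b_j$ is transported within the planes $\theta_j=\text{const}$, so $v$ does not change in time. For $s\ge4$ the map $S_{j,d}$ is $C^2$ from $H^{s+2}$ to $H^s$, with derivatives bounded on bounded sets.

For a positive definite matrix $G$, let $H_G$ be the Fourier multiplier $\e^{-k\cdot Gk}$. A \emph{pulsed map} is a finite composition of maps of the form $H_GS_{j,d}$. The aim of this section is the following result.

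\begin{proposition}\label{prop:pulsed}
Some pulsed map has a nondegenerate relative fixed point.
\end{proposition}

\subsection{The limit of strong diffusion}
Let $\Sigma$ exchange the first two coordinates and the first two components of a field. Given $t_1>0$, $t_2>1$, $T>0$ and $\gamma,\lambda\in\RR$, set
\[
Q_T=\cR^{-1}\,\Sigma\, H_G\,S_{1,\lambda e_2}\,H_{t_1I}\,S_{1,\gamma\e^Te_3}\,\cR,
\]
where
\[
k\cdot Gk=Tk_1^2+2k_1k_3+t_2|k|^2,\qquad \cR=\Pi+\e^{-T}(1-\Pi).
\]
Conjugation by $\Sigma$ turns a shear with $j=1$ into one with $j=2$. Hence $\cR Q_T^2\cR^{-1}$ is a pulsed map.

Write $b=\bar b+r$ with $\bar b=\Pi b$, and note that $\bar b_3=0$. The first shear in $Q_T$ is the vertical displacement by the mean-free function $g(\theta_1)$ with
\begin{equation}\label{eq:g}
g'=2\gamma\av{\bar b_1r_1}_1+\gamma\e^{-T}\big(\av{r_1^2}_1-\av{r_1^2}\big).
\end{equation}
Once their two profiles are frozen, the first three stages form a linear operator $\cL$, which commutes with translations in $\theta_2$ and $\theta_3$. These stages send $\cR b$ to $\cL\bar b+\e^{-T}\cL r$. By \eqref{eq:g}, the fields $\cL\bar b$ and $\cL r$ are $C^2$ functions of $(b,\e^{-T})$ up to $\e^{-T}=0$. From now on $\cL$ denotes the operator at $\e^{-T}=0$.

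\begin{lemma}\label{lem:limit}
As $T\to\infty$, the maps $Q_T:\cH\to H^7$ converge in $C^1$ on bounded sets to
\begin{equation}\label{eq:Q}
Q(b)=\Sigma\,\e^{-2k_1k_3-t_2|k|^2}\Big(\mathbf 1_{|k_1|\le1}\,\cL\bar b+\mathbf 1_{k_1=0,\,k_2\ne0}\,\cL r\Big),
\end{equation}
where the functions of $k$ act as Fourier multipliers.
\end{lemma}

\begin{proof}
The operators $\cR$ and $\Sigma$ commute. The field $\cL\bar b$ has only modes with $k_2=0$. On these, $\cR^{-1}\e^{-Tk_1^2}$ equals $1$ for $|k_1|\le1$ and is at most $\e^{-3T}$ otherwise. The multiplier $\e^{-T}\cR^{-1}\e^{-Tk_1^2}$ equals $1$ if $k_1=0\neq k_2$, and is at most $\e^{-T}$ otherwise. The remaining multiplier is smoothing because $t_2>1$.
\end{proof}

Let $V\subset\cH$ be the closed span of the modes with $k_\perp\in\{0,\pm e_1,\pm e_2\}$. By \eqref{eq:Q}, $Q(V)\subset V$ and $Q^2(\cH)\subset V$. Split $V=V'\oplus V''$, where $V'$ contains the modes with $|k_3|=1$ and $V''$ the others. Then $Q(V')\subset V'$. A field in $V'$ is determined by its horizontal part
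\[
b_\perp=\operatorname{Re}\Big[\Big(\beta+\sum_\pm p_\pm\e^{\pm i\theta_1}+\sum_\pm q_\pm\e^{\pm i\theta_2}\Big)\e^{i\theta_3}\Big],\qquad \beta,p_\pm,q_\pm\in\CC^2,
\]
and for such a field
\begin{equation}\label{eq:alpha}
g'=\operatorname{Re}(\alpha\e^{i\theta_1}),\qquad \alpha=\gamma\big(\overline{\beta_1}\,p_{+,1}+\beta_1\overline{p_{-,1}}\big).
\end{equation}
The coefficients $p_\pm$ enter $Q$ only through $\alpha$. Since $Q$ commutes with $b\mapsto b(-\,\cdot)$, it commutes with complex conjugation of $(\beta,p,q)$.

For real $\alpha$, define functions of one angle $\vartheta$ by
\[
E=\sum_{n\in\ZZ}J_n(\alpha)\e^{-t_1n^2}\e^{-in\vartheta}=\e^{t_1\partial_\vartheta^2}\e^{-i\alpha\sin\vartheta},\qquad
\psi'=\tfrac12\e^{-2t_1}\big(|E|^2-\av{|E|^2}\big),\quad\av{\psi}=0 .
\]
We have $E(-\vartheta)=\overline{E(\vartheta)}=E(\vartheta+\pi)$, so $\psi$ is odd and $\pi$-periodic. For real $\Lambda$, the following numbers are therefore real:
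\[
\Gamma=\av{E\psi'},\quad A_0=\av{E\e^{-i\vartheta}},\quad A_1=\av{E\psi'\e^{-i\vartheta}},\quad
I_0=\av{E\cos\Lambda\psi},\quad I_1=\av{E\psi'\cos\Lambda\psi}.
\]

\begin{lemma}\label{lem:formulas}
Suppose that $\alpha$ in \eqref{eq:alpha} is real. Set $\Lambda=\lambda|\beta_1|^2$, $\rho=\e^{-t_1-t_2}$ and $\omega_\pm=\pm\e^{\mp2-t_1-2t_2}$. Then the coefficients of $Q(b)$ are
\begin{equation}\label{eq:formulas}
\begin{aligned}
\tilde\beta&=\rho\,\big(J_0(\alpha)\beta_2+\Lambda\Gamma\beta_1,\ J_0(\alpha)\beta_1\big),\\
\tilde q_\pm&=\omega_\pm\big(A_0\beta_2+\Lambda A_1\beta_1,\ A_0\beta_1\big),\\
\tilde p_\pm&=\rho^2\big(I_0q_{\pm,2}+\Lambda I_1q_{\pm,1},\ I_0q_{\pm,1}\big).
\end{aligned}
\end{equation}
For complex $\alpha$, the formulas for $\tilde\beta$ and $\tilde p_\pm$ hold with $|\alpha|$ in place of $\alpha$.
\end{lemma}

\begin{proof}
We follow the horizontal components and omit the factor $\e^{i\theta_3}$. The displacement $g=\alpha\sin\theta_1$ and the multiplier $H_{t_1I}$ turn $\beta$ into $\e^{-t_1}E(\theta_1)\beta$. The second shear is then the displacement by $\Lambda\psi(\theta_1)e_2$. Hence
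\[
\cL\beta=\e^{-t_1}E\,(\beta+\Lambda\psi'\beta_1e_2),\qquad
\cL(q_\pm\e^{\pm i\theta_2})=\e^{-2t_1}E\,\e^{\mp i\Lambda\psi}(q_\pm+\Lambda\psi'q_{\pm,1}e_2)\,\e^{\pm i\theta_2}.
\]
By the symmetries of $E$ and $\psi$, the coefficients of $\e^{\pm i\vartheta}$ in $E$ and $E\psi'$ are $\pm A_0$ and $\pm A_1$. For the same reason, $E\sin\Lambda\psi$ and $E\psi'\sin\Lambda\psi$ have mean zero. Inserting this in \eqref{eq:Q} gives \eqref{eq:formulas}. The last claim follows by a translation in $\theta_1$.
\end{proof}

\subsection{The fixed point}
Let $\alpha_0>0$ be a zero of $J_0$. Then $J_0'(\alpha_0)=-J_1(\alpha_0)\ne0$ and $J_2(\alpha_0)=2J_1(\alpha_0)/\alpha_0\neq0$. In particular $A_0=-J_1(\alpha_0)\e^{-t_1}\ne0$. We evaluate all quantities at $\alpha=\alpha_0$ and $\Lambda=\lambda$, and set
\[
R(\lambda)=A_0I_0+\lambda^2A_1I_1 .
\]

\begin{lemma}\label{lem:R}
If $t_1$ is large, then $\Gamma\neq0$ and the entire function $R$ is not identically zero.
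\end{lemma}

\begin{proof}
Since $\av{E}=J_0(\alpha_0)=0$, we have $R(\lambda)=\lambda^2\big(A_1\Gamma-\frac12A_0\av{E\psi^2}\big)+O(\lambda^4)$. Let $\kappa=\e^{-2t_1}A_0^2$. As $t_1\to\infty$, uniformly in $\vartheta$,
\[
\operatorname{Im}E=2A_0(\sin\vartheta+o(1)),\qquad \operatorname{Re}E=2J_2\e^{-4t_1}(\cos2\vartheta+o(1)),\qquad \psi'=-\kappa(\cos2\vartheta+o(1)).
\]
Only $\operatorname{Re}E$ contributes to $\Gamma$ and to $\av{E\psi^2}$. Also $\av{\cos2\vartheta\,\sin^22\vartheta}=0$. Thus
\[
\Gamma=-\kappa J_2\e^{-4t_1}(1+o(1)),\qquad A_1=\tfrac12\kappa A_0(1+o(1)),\qquad \av{E\psi^2}=o(\kappa^2\e^{-4t_1}),
\]
and the coefficient of $\lambda^2$ is not zero.
\end{proof}

Fix such a $t_1$. Take $\lambda$ with the sign of $\Gamma$, with $|\lambda|$ large and $R(\lambda)\ne0$. Define $t_2>1$ and $\gamma$ by
\begin{equation}\label{eq:choice}
\rho\lambda\Gamma=1,\qquad \gamma\rho^2(\omega_++\omega_-)R(\lambda)=\alpha_0 .
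\end{equation}
By \eqref{eq:alpha} and \eqref{eq:formulas}, the field $b^\circ\in V'$ with
\[
\beta=(1,0),\qquad q_\pm=\omega_\pm(\lambda A_1,A_0),\qquad p_\pm=\rho^2\omega_\pm(R,\lambda A_1I_0)
\]
is a fixed point of $Q$. It contains the modes $e_3$, $e_1+e_3$ and $e_2+e_3$, so the fields $\partial_jb^\circ$ are linearly independent.

\subsection{Proof of Proposition \ref{prop:pulsed}}
We show that, for a suitable $\lambda$, the eigenvalues $\pm1$ of $DQ(b^\circ)$ have total algebraic multiplicity at most three. Then $b^\circ$ is a nondegenerate fixed point of $Q^2$, and the proposition follows from Lemmas \ref{lem:limit} and \ref{lem:persist}. Since $Q^2(\cH)\subset V$, it suffices to consider variations in $V$.

\medskip
\emph{Step 1: variations in $V''$.} By orthogonality in $\theta_3$, these do not change the two shear profiles to first order. So $DQ(b^\circ)$ preserves $V''$, and acts on it by \eqref{eq:Q} with $\cL$ frozen. On the kernel of $\Pi$ it is nilpotent: the modes $k_\perp=\pm e_2$ are sent to $k_\perp=\pm e_1$, and those are sent to zero.

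The quotient by this kernel consists of the horizontal fields with $k_\perp=0$ and $|k_3|\ge2$. The induced map has $L^2$ norm at most
\[
\e^{-4t_2}\big(1+|\lambda|\|\psi'\|_{L^\infty}\big)=\e^{4t_1}(\lambda\Gamma)^{-4}\big(1+|\lambda|\|\psi'\|_{L^\infty}\big).
\]
This is less than $1$ for large $|\lambda|$, so $\pm1$ are not eigenvalues on $V''$.

\medskip
\emph{Step 2: imaginary variations in $V'$.} The coefficients of $b^\circ$ are real, so $DQ(b^\circ)$ preserves the real and the imaginary variations. An imaginary variation leaves $|\alpha|$ and $|\beta_1|$ unchanged to first order. Hence $(\dot\beta_1,\dot\beta_2)$ is sent to $(\dot\beta_1,0)$, which accounts for one nonzero eigenvalue.

On the invariant subspace $\dot\beta=0$, the map has the form $(\dot p,\dot q)\mapsto(L_1\dot q,L_2\dot p)$. The operator $L_2$ factors through the real number $\operatorname{Im}\dot\alpha$. The square of the map therefore has rank at most two. In total there are at most three nonzero eigenvalues, counted with multiplicity.

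\medskip
\emph{Step 3: real variations in $V'$.} Consider a real eigenvector with eigenvalue $\mu=\pm1$. The first line of \eqref{eq:formulas}, together with \eqref{eq:choice}, gives
\begin{equation}\label{eq:betadot}
\dot\beta_1=\frac{\partial_\alpha\Gamma}{(\mu-3)\Gamma}\,\dot\alpha,\qquad
\lambda\dot\beta_2=\frac{\mu J_0'}{\Gamma}\,\dot\alpha .
\end{equation}
The other two lines give $\dot p_{\pm,1}=\rho^2\omega_\pm\cE$, where $\dot\Lambda=2\lambda\dot\beta_1$ and
\[
\cE=\mu A_0\dot I_0+\mu\lambda A_1(\Lambda I_1)^{\displaystyle\cdot}+I_0(A_0\beta_1)^{\displaystyle\cdot}+A_0I_1\,\lambda\dot\beta_2+\lambda I_1(\Lambda A_1\beta_1)^{\displaystyle\cdot}.
\]
Differentiating \eqref{eq:alpha} and using \eqref{eq:choice}, we get
\[
\cE+R\,(\dot\beta_1-\dot\alpha/\alpha_0)=0 .
\]
After substitution of \eqref{eq:betadot}, this reads $\Theta_\mu(\lambda)\dot\alpha=0$, for an entire function $\Theta_\mu$ that does not involve $t_2$ or $\gamma$. At $\lambda=0$ we have $R=I_0=0$, $\dot I_0=J_0'\dot\alpha$ and $I_1=\Gamma$. Thus
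\[
\Theta_\mu(0)=2\mu A_0J_0'(\alpha_0)\neq0 .
\]
We may therefore choose our large $\lambda$ outside the discrete zero set of $R\,\Theta_1\Theta_{-1}$. Then $\dot\alpha=0$, and \eqref{eq:betadot} and \eqref{eq:formulas} give in turn $\dot\beta=0$, $\dot q=0$ and $\dot p=0$. So no such eigenvector exists, and the proof is complete. \qed

\section{Existence of self-sustaining shears}\label{sec:shear}

In this section we transfer Proposition \ref{prop:pulsed} to the cell problem.

\begin{MAINtheorem}\label{thm:shear}
There exists a self-sustaining profile $a\in C^\infty(\TT;\RR^2)$.
\end{MAINtheorem}

We embed \eqref{eq:cell} in the family of systems
\begin{equation}\label{eq:general}
\partial_tb+v\cdot\nabla b-b\cdot\nabla v=\nabla\cdot G(t)\nabla b,\qquad
\widehat v(t,k)=M(t,k)\,\widehat{b\cdot\nabla b}(t,k)\quad(k\ne0),
\end{equation}
with $\av{v}=0$, on a bounded time interval. Here $G$ is symmetric, and the real matrix $M$ is even in $k$ and has range in $k^\perp$. We call $(G,M)$ \emph{$K$-admissible} if $K^{-1}\le G\le K$ and $|M|\le K|k|^{-2}$. We call it \emph{good} if its solution map over the whole interval has a nondegenerate relative fixed point. The cell problem corresponds to the pair $(\eta G_a,M[G_a])$, where
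\begin{equation}\label{eq:mobility}
M[G](k)=\frac1{k\cdot Gk}\Big(I-\frac{Gk\otimes k}{k\cdot Gk}\Big).
\end{equation}

\subsection{Continuity with respect to the coefficients}

\begin{lemma}\label{lem:weak}
Let $(G_n,M_n)$ and $(G,M)$ be $K$-admissible on the same interval. Assume that $G_n\to G$ and $M_n(\cdot,k)\to M(\cdot,k)$ weakly-$*$ in $L^\infty_t$, for every $k$. If $(G,M)$ is good, then so is $(G_n,M_n)$ for large $n$.
\end{lemma}

\begin{proof}
For $s\ge6$ the nonlinearity of \eqref{eq:general} is a bounded cubic map from $H^s$ to $H^{s-1}$, also on complex fields. The linear propagator over a time $t$ gains $\ell$ derivatives at the cost $Ct^{-\ell/2}$. Fix a ball in the complexification of $\cH$, and a subinterval whose length is small in terms of $K$ and of the radius. By iteration of Duhamel's formula, the solution maps $\Phi_n$ and $\Phi$ over this subinterval are holomorphic on the ball. Moreover, the solutions are bounded in $L^\infty_tH^6$ and their final values are bounded in $H^8$, uniformly in $n$.

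Take data in the ball with $b_n^0\rightharpoonup b^0$ weakly. The solutions $b_n$ are bounded in $W^{1,\infty}_tH^4$, so a subsequence converges in $C_tH^5$. The velocities are bounded in $L^\infty_tH^7$, and each of their Fourier coefficients converges weakly-$*$. We can thus pass to the limit in \eqref{eq:general}. By uniqueness, $\Phi_n(b_n^0)\to\Phi(b^0)$ in $H^7$.

In the same way $\Phi(b_n^0)\to\Phi(b^0)$. Hence $\Phi_n\to\Phi$ uniformly on the ball, and Cauchy's estimates give $C^1$ convergence on smaller balls. Composing finitely many such maps, we obtain $C^1$ convergence of the full solution maps near the relative fixed point. Lemma \ref{lem:persist} concludes the proof.
\end{proof}

For $d\perp e_j$, let $M_{j,d}(le_j)=-l^{-2}\,d\otimes e_j$, and let $M_{j,d}(k)=0$ for $k\notin\ZZ e_j$. For this multiplier the velocity in \eqref{eq:general} is $v=\varphi_j[b]d$.

\begin{lemma}\label{lem:ideal}
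Let $\Phi_\kappa$ be the time-one map of the pair $(\kappa I,M_{j,d})$. As $\kappa\to0$, the maps $\Phi_\kappa:\cH\to H^4$ converge to $S_{j,d}$ in $C^1$ on bounded sets.
\end{lemma}

\begin{proof}
All constants below are uniform for $\kappa\in[0,1]$ and for data in a bounded set. The component $b_j$ solves a scalar advection--diffusion equation. The maximum principle bounds $b_j$, hence $\nabla v$, and then $b$, in $L^\infty$. The usual commutator estimate gives
\[
\frac{\dd}{\dd t}\|b\|_6\lesssim\|\nabla v\|_{L^\infty}\|b\|_6+\|b\|_{L^\infty}\|\nabla v\|_6\lesssim\|b\|_{L^\infty}^2\|b\|_6 .
\]
So $b$ is bounded in $H^6$, and $v$ in $H^7$, on $[0,1]$. A first variation satisfies
\[
(\partial_t+v\cdot\nabla-\kappa\Delta)\dot b=\dot b\cdot\nabla v+b\cdot\nabla\dot v-\dot v\cdot\nabla b,
\]
and the right-hand side is bounded in $H^s$ by $C\|\dot b\|_s$ for $s=4,5$. First variations are therefore bounded in $H^5$. Second variations solve the same equation with a source bounded in $H^4$. Thus the $\Phi_\kappa$ are bounded in $C^2$ as maps into $H^4$.

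The difference of the solutions with diffusivities $\kappa$ and $0$ obeys the same $H^4$ estimate, with a source of size $O(\kappa)$. So $\Phi_\kappa-S_{j,d}=O(\kappa)$ in $H^4$. Interpolation between $C^0$ and $C^2$ proves the claim.
\end{proof}

\subsection{Nearly degenerate metrics}
For $\delta\in(0,1]$ and $n\in\RR^3$ with $n_3=1$, set
\[
G^\delta(n)=\delta^2\operatorname{diag}(1,1,0)+n\otimes n,\qquad M^\delta(n)=\delta^3M[G^\delta(n)].
\]
Note that $G_a=\sigma^2G^{1/\sigma}(n)$ for $n=(-a/\sigma,1)$.

\begin{lemma}\label{lem:degenerate}
For $n$ in a bounded set, $|M^\delta(n)(k)|\le C|k|^{-2}$ uniformly in $\delta$. As $\delta\to0$, the following limits hold for each $k\neq0$.
\begin{enumerate}
\item $M^\delta(n)\to0$ for every fixed $n$.
\item If $n^\perp\cap\ZZ^3=\ZZ e_j$ with $j\in\{1,2\}$, then $M^\delta(n+\delta\mu e_j)\to\mu(1+\mu^2)^{-2}M_{j,n}$ for every $\mu\in\RR$.
\end{enumerate}
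\end{lemma}

\begin{proof}
With $G=G^\delta(n)$ we have $k\cdot Gk\gtrsim\delta^2|k|^2$ and $|Gk|\lesssim(k\cdot Gk)^{1/2}$. By \eqref{eq:mobility}, this gives the bound. If $n\cdot k\ne0$, then $M[G](k)$ stays bounded as $\delta\to0$, in both cases. If $n\cdot k=0$ in the first case, then $Gk=\delta^2k_\perp\ne0$ and $M[G](k)=O(\delta^{-2})$. It remains to consider $k=le_j$ in the second case. There
\[
k\cdot Gk=\delta^2l^2(1+\mu^2),\qquad Gk=\delta\mu l\,n+O(\delta^2),
\]
and the limit follows from \eqref{eq:mobility}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:shear}}\

\medskip
\emph{Step 1: a uniformly parabolic system.} In the pulsed map of Proposition \ref{prop:pulsed}, replace each shear by the map $\Phi_\kappa$ of Lemma \ref{lem:ideal}. Each shear is followed by a smoothing operator $H_G$, which is the time-one map of $(G,0)$. By Lemma \ref{lem:persist}, for small $\kappa>0$ we obtain a good, piecewise constant pair $(G,M)$. On each piece $M$ is either zero or of the form $M_{j,d}$. After rescaling time on each piece, we may assume that $G_{33}=1$ throughout, on some interval $[0,t_*]$.

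\medskip
\emph{Step 2: convex combinations.} Every positive definite matrix $G$ is a sum of three terms $p_i\,n_i\otimes n_i$, with $p_i>0$ and $n_i\cdot e_3=1$. To see this, write $G=\sum_iG^{1/2}o_i\otimes G^{1/2}o_i$ for an orthonormal basis in which no $o_i$ is orthogonal to $G^{1/2}e_3$. The weights satisfy $\sum p_i=G_{33}$. We use this decomposition on the pieces where $M=0$.

On a piece where $M=M_{j,d}$, let $n_1$ and $n_2$ be the vectors $e_3\pm\sqrt2\,e_{3-j}$. They span $e_j^\perp$, and both satisfy $n_i^\perp\cap\ZZ^3=\ZZ e_j$. Choose $p_1,p_2>0$ so small that $G-\sum_{i\le2}p_i\,n_i\otimes n_i$ is positive definite, and decompose this remainder as above. Fix a large constant $m_0$, common to all pieces. Then we can find $\mu_1,\mu_2\in\RR$ with
\[
m_0\sum_{i\le2}p_i\,\mu_i(1+\mu_i^2)^{-2}\,n_i=d .
\]
Set $n_i^\delta=n_i+\delta\mu_ie_j$ for these two vectors, and $n_i^\delta=n_i$ for all the others. By Lemma \ref{lem:degenerate}, the piecewise constant pairs
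\begin{equation}\label{eq:convex}
\sum_ip_i\,\big(G^\delta(n_i^\delta),\,m_0M^\delta(n_i^\delta)\big)
\end{equation}
are $K$-admissible, with one $K$ for all small $\delta$, and converge to $(G,M)$. By Lemma \ref{lem:weak}, the pair \eqref{eq:convex} is good for $\delta=1/\sigma$ with some large $\sigma\in\NN$. We fix this $\delta$.

\medskip
\emph{Step 3: rapid switching.} Divide each piece into many equal intervals. On each of them, let $n(t)$ take the value $n_i^\delta$ during a fraction $p_i$ of the time. The pairs
\begin{equation}\label{eq:realized}
\big(G^\delta(n(t)),\,m_0M^\delta(n(t))\big)
\end{equation}
are uniformly admissible, since $\delta$ is fixed. They converge weakly-$*$ to \eqref{eq:convex} as the subdivision is refined, so one of them is good. By Lemma \ref{lem:weak} again, it remains good if we mollify the $t_*$-periodic extension of $n$, and add a small horizontal constant to make its mean rational.

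Finally, put $z=2\pi t/t_*$, $a=-\sigma n_\perp$ and $\eta=t_*/(2\pi\sigma^2)$. Then \eqref{eq:realized} becomes $(\eta G_a,\,m_1M[G_a])$ for a constant $m_1>0$. Multiplication of $b$ by $\sqrt{m_1}$ turns the corresponding system into \eqref{eq:cell}. \qed

\section{Construction of the force and proof of Theorem \ref{thm:main}}\label{sec:lift}

If $(u,B)$ solves \eqref{MHD} with data $(\nu,\eps,f)$, then $\lambda(u,B)(\lambda t,x)$ solves it with data $(\lambda\nu,\lambda\eps,\lambda^2f)$. It is therefore enough to prove Theorem \ref{thm:main} for one small value of $\nu$.

Let $a_\star$ be self-sustaining, with parameters $\sigma$ and $\eta_\star$. Translate the solution of \eqref{eq:cell} that starts at the relative fixed point by a suitable linear function of $z$. This gives $c_\star\in\RR^3$ and a smooth solution $(b_\star,v_\star)$ on $\TT^4$ of \eqref{eq:cell}, with $\partial_z$ replaced by $\partial_z+c_\star\cdot\nabla_\theta$.

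\subsection{The two-scale form of the equations}
Let $a$ have the same mean as $a_\star$, and let $U=(a,1)$. Let $N\in\NN$ be a multiple of the denominators of this mean. Set $h=1/N$ and $\eta=\eps N^2$. Given $c\in\RR^3$, we evaluate functions on $\TT^4$ at
\begin{equation}\label{eq:phase}
z=x_3,\qquad \theta=N\Big(x_\perp-\int_0^{x_3}a,\ \ \sigma(x_3-t)\Big)+ct .
\end{equation}
This produces functions on $\RR\times\TT^3$. The operators $\partial_t+U\cdot\nabla_x$ and $h\nabla_x$ become
\[
\cD=\partial_z+c\cdot\nabla_\theta,\qquad
\nabla_a=\big(\partial_1,\ \partial_2,\ \sigma\partial_3-a\cdot\nabla_{\theta_\perp}+h\partial_z\big).
\]
The components of $\nabla_a$ commute with each other, and
\begin{equation}\label{eq:comm}
[\cD,\nabla_a]=-e_3\,a'\cdot\nabla_{\theta_\perp}.
\end{equation}
We write $\Delta_a=\nabla_a\cdot\nabla_a$, and $\nabla_0$ for $\nabla_a$ with $a=0$. For $u=U+hW$, system \eqref{MHD} follows from $\nabla_a\cdot W=\nabla_a\cdot B=0$ and
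\begin{align}
(\cD-\eta\Delta_a)B-B_3U'+\nabla_a\cdot(W\otimes B-B\otimes W)&=0,\label{eq:ind}\\
(h^2\cD-\nu\Delta_a)W+h^2W_3U'-\nabla_a\cdot\tau+\nabla_ap&=h(f-U'+\nu U''),\label{eq:mom}
\end{align}
where $\tau=B\otimes B-h^2W\otimes W$.

These equations make sense for all $h\ge0$. Let $F_a$ be the matrix with columns $e_1,e_2,U/\sigma$. At $h=0$ we have $\nabla_a=F_a^{-T}\nabla_\theta$, while $F_a^{-1}F_a^{-T}=G_a$ and $(\partial_zF_a)b=(F_ab)_3U'$. Hence the substitution
\begin{equation}\label{eq:subst}
B=\sqrt\nu\,F_ab,\qquad W=F_av
\end{equation}
turns \eqref{eq:ind}--\eqref{eq:mom} at $h=0$ into \eqref{eq:cell}, with $\cD$ in place of $\partial_z$. Let $(B_\star,W_\star)$ correspond to $(b_\star,v_\star,a_\star)$. Our reference force is the smooth horizontal field
\[
f_\star=a_\star'-\nu a_\star''-\av{B_{\star,3}B_{\star,\perp}}' .
\]

\subsection{Uniform linear estimates}
Unless stated otherwise, constants may depend on $\nu$ and on the objects marked with a star. They do not depend on $h$, which is small.

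\begin{lemma}\label{lem:linear}
Let $a$ be smooth, $c\in\RR^3$, $\mu>0$, and let $s\ge0$ be an integer. For small $h\ge0$, the operator $\kappa\cD-\mu\Delta_a$ is an isomorphism from the space with norm $\|\nabla_0^2g\|_s+\kappa\|g\|_{s+1}$ onto $H^s(\TT^4)$, with bounds independent of $h$ and $\kappa$, in each of the following cases:
\begin{enumerate}
\item $\kappa\in[0,1]$, and both spaces are restricted to functions with $\Pi g=0$;
\item $\kappa=1$, and both spaces are restricted to functions of mean zero on $\TT^4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\phi=(\kappa\cD-\mu\Delta_a)g$ with $\Pi g=0$, so that $\|g\|_0\le\|\nabla_ag\|_0$. The operators $\cD$ and $\nabla_a$ are skew-adjoint. Testing with $g$ gives $\|\nabla_ag\|_0\lesssim\|\phi\|_0$. Testing with $-\Delta_ag$ and using \eqref{eq:comm} gives
\[
\mu\|\nabla_a^2g\|_0^2\le\|\phi\|_0\|\Delta_ag\|_0+C\|\nabla_ag\|_0^2 .
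\]
Hence $\|\nabla_0^2g\|_0+\kappa\|\cD g\|_0\lesssim\|\phi\|_0$. For small $h$, the derivatives $\partial_z$ and $\nabla_\theta$ are combinations of $\cD$ and $\nabla_a$ with bounded coefficients. This proves the estimate for $s=0$.

Derivatives in $\theta$ commute with the operator. The commutator $[\partial_z^j,\Delta_a]g$ is controlled by the terms $\nabla_0^2\partial_z^ig$ with $i<j$. So the estimate follows for all $s$ by induction. It is uniform along the segment from $0$ to $a$, and at $a=0$ the operator is inverted by Fourier series. The method of continuity gives the first case.

The operator commutes with $\Pi$. For $\kappa=1$, its symbol on the range of $\Pi$ is $i(m+c_3k_3)+\mu\xi^2$, where
\[
\xi=\sigma k_3+hm .
\]
For $(m,k_3)\ne0$ and small $h$ we have $|m+c_3k_3|+|\xi|\gtrsim|m|+|k_3|\ge1$. The modulus of the symbol is therefore comparable to $|m|+|k_3|+\xi^2$. This gives the second case.
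\end{proof}

Since $H^3(\TT^4)$ is an algebra, Lemma \ref{lem:linear} with $\kappa=0$ and a Neumann series define $\Delta_a^{-1}(1-\Pi)$ on $H^3$, for all complex $a$ near $a_\star$ in $H^4(\TT)$. The projection
\[
P_a=\big(I-\nabla_a\nabla_a\cdot\Delta_a^{-1}\big)(1-\Pi)
\]
is then uniformly bounded on $H^3$, and holomorphic in $a$.

The modes with $k_\perp=0$ need separate care, because $\xi$ can vanish. Let $K$ be the multiplier on these modes with symbol
\[
K(m,k_3)=\frac{i\xi}{ih^2(m+c_3k_3)+\nu\xi^2}\quad(k_3\ne0),\qquad K(m,0)=0 .
\]

\begin{lemma}\label{lem:K}
For $c_3$ in a bounded subset of $\CC$ and small $h\geq0$,
\[
(1+|\xi|)\,|K(m,k_3)|\lesssim\min\big\{h^{-1/2},(1+|m|)^{1/2}\big\}.
\]
\end{lemma}

\begin{proof}
Either $|\xi|\ge|k_3|/2$ or $h|m|\ge|k_3|/2$. In both cases $h|k_3|\lesssim\xi^2+h^2|m|$. The term $h^2c_3k_3$ is thus negligible, and $|K|\lesssim|\xi|/(\xi^2+h^2|m|)$. In particular $|\xi K|\lesssim1$, which settles the first case. In the second case, $|K|\lesssim(h^2|m|)^{-1/2}\lesssim h^{-1/2}\lesssim|m|^{1/2}$.
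\end{proof}

\subsection{Main proposition and proof of Theorem \ref{thm:main}}
Our unknown is $X=(B,w,a,c)$, where $B$ has mean zero on $\TT^4$, $\Pi w=0$, and $a-a_\star$ has mean zero. We use the norm
\[
\|X\|=\|B\|_4+\|\nabla_0^2B\|_3+\|\nabla_0^2w\|_3+h^2\|w\|_4+\|a\|_4+|c| .
\]
Given $X$, set
\[
\Xi=\Pi(B_3B_\perp-h^2w_3w_\perp),\qquad W=w+K\Xi .
\]
Then $W_3=w_3$, and $\Xi$ is the horizontal part of the third row of $\Pi\tau$. By Lemma \ref{lem:K},
\begin{equation}\label{eq:W}
\|W\|_3+\|\nabla_0W\|_3\lesssim\|\nabla_0^2w\|_3+\|B_3B_\perp\|_{7/2}+h^{3/2}\|w_3w_\perp\|_3 .
\end{equation}
Let $\cF_1(X)$ be the left-hand side of \eqref{eq:ind} minus its mean over $\TT^4$, and let
\begin{align*}
\cF_2(X)&=(h^2\cD-\nu\Delta_a)w-P_a\big(\nabla_a\cdot\tau-2h^2w_3U'\big)-h^2w_3U',\\
\cF_3(X)&=a'-\nu a''-\av{\Xi}'-f,\\
\cF_4(X)&=\Big(\int_{\TT^4}B\cdot\partial_jB_\star\Big)_{j=1,2,3}.
\end{align*}
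The map $\cF$ takes values in $H^3(\TT^4)\times H^3(\TT^4)\times H^2(\TT)\times\RR^3$. We restrict the first and third factors to mean zero, and the second to the kernel of $\Pi$. From \eqref{eq:comm} we get
\begin{equation}\label{eq:div}
\nabla_a\cdot\cF_1=(\cD-\eta\Delta_a)(\nabla_a\cdot B),\qquad
\nabla_a\cdot\cF_2=(h^2\cD-\nu\Delta_a)(\nabla_a\cdot w).
\end{equation}
For $(h,\eta,f)=(0,\eta_\star,f_\star)$, the point $X_\star=(B_\star,(1-\Pi)W_\star,a_\star,c_\star)$ is a zero of $\cF$.

\begin{proposition}\label{prop:main}
Let $\nu$ be small enough, and let $r>0$. If $h>0$, $|\eta-\eta_\star|$ and $\|f-f_\star\|_2$ are small enough, then $\cF$ has a zero with $\|X-X_\star\|\le r$.
\end{proposition}

We first deduce the theorem from this proposition.

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1: zeros of $\cF$ are solutions.} Let $\cF(X)=0$ with $X$ close to $X_\star$. By \eqref{eq:div} and the $L^2$ estimate in the proof of Lemma \ref{lem:linear}, we have $\nabla_a\cdot B=\nabla_a\cdot w=0$. The field $K\Xi$ is horizontal and independent of $\theta_\perp$, so $\nabla_a\cdot W=0$ as well.

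The left-hand side of \eqref{eq:ind} is a constant vector. Averaging its third component in $\theta$, we see that $(\partial_z-\eta h^2\partial_z^2)\av{B_3}$ is constant. Hence $\av{B_3}=0$. The constant vector is the mean of $-B_3U'$, so it vanishes, and \eqref{eq:ind} holds.

We check \eqref{eq:mom} mode by mode. For $k_\perp\ne0$ it is the equation $\cF_2=0$, since $1-\Pi-P_a$ takes values in gradients. For $k_\perp=0$, its vertical component determines the pressure. Its horizontal component is the definition of $K\Xi$ when $k_3\neq0$, and the equation $\cF_3=0$ when $k_3=0$.

Thus \eqref{eq:phase} gives a $C^1$ solution of \eqref{MHD}, which is smooth by parabolic regularity. The force is invariant under horizontal translations, so the Galilean transformation with velocity $hc_\perp$ removes $t$ from $\theta_\perp$. The solution then has period $2\pi/(\sigma N-c_3)$. The spatial mean of $B$ is conserved, and its time average is the mean of $B$ over $\TT^4$. Hence it is zero.

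\medskip
\emph{Step 2: the bounds.} Fix a small $r$, and a smooth mean-free horizontal force $f(x_3)$ close enough to $f_\star$ in $H^2$. We may take a trigonometric polynomial. Given $\eps$, let $N$ be the admissible integer nearest to $\sqrt{\eta_\star/\eps}$. Then $h\to0$ and $\eta\to\eta_\star$ as $\eps\to0$, so Proposition \ref{prop:main} applies for all small $\eps$. We have
\[
\nabla_xu=e_3\otimes U'+\nabla_aW,\qquad \sqrt\eps\,\nabla_xB=\sqrt\eta\,\nabla_aB .
\]
The upper bound in \eqref{eq:main} follows from \eqref{eq:W} and the embedding $H^3(\TT^4)\subset L^\infty$.

Moreover, $B$ and $\nabla_aB$ lie within $C(r+h)$, in $L^\infty$, of the nonzero smooth functions $B_\star$ and $F_{a_\star}^{-T}\nabla_\theta B_\star$. If a smooth function on $\TT^4$ is evaluated at \eqref{eq:phase}, only its modes with $k_\perp=0$ and $m=-\sigma Nk_3$ contribute to its mean in $x$. That mean therefore converges to the mean over $\TT^4$ as $N\to\infty$, uniformly in $t$. Applying this to $|B_\star|^2$ and $|F_{a_\star}^{-T}\nabla_\theta B_\star|^2$ gives the lower bounds in \eqref{eq:main}, provided $r$ is small.
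\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}
We verify the hypotheses of Lemma \ref{lem:newton}, uniformly for $(h,\eta)$ near $(0,\eta_\star)$.

\medskip
\emph{Step 1: bounds and consistency.} By \eqref{eq:W} and the algebra property, $\cF$ is holomorphic and uniformly bounded on a complex ball of fixed radius around $X_\star$. Its second derivative is therefore uniformly bounded on a smaller ball.

Let $\Delta^{(h)}$ denote $\Delta_{a_\star}$ on the kernel of $\Pi$. For smooth $g$, we have
\[
(\Delta^{(h)})^{-1}g-(\Delta^{(0)})^{-1}g=(\Delta^{(h)})^{-1}(\Delta^{(0)}-\Delta^{(h)})(\Delta^{(0)})^{-1}g,
\]
which is $O(h)$ in the norms of Lemma \ref{lem:linear}. The symbol of $K$ converges pointwise as $h\to0$, with the bound of Lemma \ref{lem:K}. Since $X_\star$ is smooth, $\cF(X_\star)\to0$ as $(h,\eta,f)\to(0,\eta_\star,f_\star)$.

\medskip
\emph{Step 2: an a priori estimate.} Let $Y=D\cF(X_\star)\dot X$. We use the third, second and first equations in this order, together with Lemmas \ref{lem:linear} and \ref{lem:K}. This gives
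\begin{align*}
\|\dot a\|_4&\lesssim\|Y\|+\|\dot B\|_3+h\|\dot X\|,\\
\|\nabla_0^2\dot w\|_3+h^2\|\dot w\|_4&\lesssim\|Y\|+\|\dot B\|_3+\|\nabla_0\dot B\|_3+\|\dot a\|_4+h\|\dot X\|,\\
\|\dot B\|_4+\|\nabla_0^2\dot B\|_3&\lesssim\|Y\|+\|\dot B\|_{7/2}+\|\nabla_0\dot B\|_3+\|\nabla_0^2\dot w\|_3+\|\dot a\|_4+|\dot c| .
\end{align*}
Since $\|\nabla_0\dot B\|_3^2\le\|\nabla_0^2\dot B\|_3\|\dot B\|_3$, interpolation yields
\begin{equation}\label{eq:apriori}
\|\dot X\|\lesssim\|D\cF(X_\star)\dot X\|+\|\dot B\|_0+|\dot c| .
\end{equation}

For fixed $h>0$, the operator $D\cF(X_\star)$ is Fredholm of index zero. Indeed, the diagonal operators $\cD-\eta\Delta_a$, $h^2\cD-\nu\Delta_a$ and $\partial_z-\nu\partial_z^2$ are isomorphisms. Together with the terms in $\dot a$ they form an invertible triangular operator. The other terms in $\dot B$ and $\dot w$ are compact, because $\|\nabla_0g\|_{7/2}^2\le\|\nabla_0^2g\|_3\|g\|_4$. Finally, the three unknowns $\dot c$ match the three equations $\cF_4$.

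\medskip
\emph{Step 3: injectivity at $h=0$.} Let $D\cF(X_\star)\dot X=0$ with $(h,\eta)=(0,\eta_\star)$. Averaging the first equation in $\theta$, we find that $\av{\dot B}'-\av{\dot B_3}U'$ is constant. This forces $\av{\dot B}=0$, and the constant is zero. Differentiating \eqref{eq:div}, we see that the variations of $\nabla_a\cdot B$ and $\nabla_a\cdot w$ vanish.

Let $\dot b$ be the variation of the field $b$ in \eqref{eq:subst}. It is mean-free and divergence-free in $\theta$, and it solves the cell problem linearized in $(b,c,a)$. By parabolic smoothing it takes values in $\cH$. The profile $a$ enters \eqref{eq:cell} without derivatives, so $\dot a$ contributes a source of size at most $C\|\dot a\|_0$ in $L^2(\TT;\cH)$. Here and in the rest of this step, $C$ is independent of $\nu$.

The field $\dot b+z\,\dot c\cdot\nabla_\theta b_\star$ solves the same equation without the term in $\dot c$. With $L$ as in Definition \ref{def:self}, Duhamel's formula gives
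\[
\big\|(L-I)\dot b(0)-2\pi\,\dot c\cdot\nabla_\theta b_\star(0)\big\|_6\le C\|\dot a\|_0 .
\]
By nondegeneracy, the operator \eqref{eq:bordered} is invertible. So $|\dot c|\le C\|\dot a\|_0$, and $\dot b$ lies within $C\|\dot a\|_0$ of the span of the fields $\partial_jb_\star$. The equations $\cF_4$ say that $\dot B$ is orthogonal to the fields $\partial_jB_\star$. It follows that $\|\dot B\|_0\le C\sqrt\nu\,\|\dot a\|_0$.

The third equation now gives
\[
\|\dot a\|_0\le\|\dot a-\nu\dot a'\|_0\le C\|B_\star\|_{L^\infty}\|\dot B\|_0\le C\nu\|\dot a\|_0 .
\]
We fix $\nu$ so small that $C\nu<1$. Then $\dot a$, $\dot c$ and $\dot B$ vanish, and so does $\dot w$ by the second equation.

\medskip
\emph{Step 4: conclusion.} Suppose that $\|\dot X_n\|=1$ and $D\cF(X_\star)\dot X_n\to0$ along a sequence $(h_n,\eta_n)\to(0,\eta_\star)$. A subsequence converges weakly in $H^4\times H^3\times H^4\times\RR^3$ to some $\dot X$. By \eqref{eq:apriori} and Rellich's theorem, $(\dot B,\dot c)\ne0$.

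We can pass to the limit in the equations in the sense of distributions. For the terms with $K$, this follows from the convergence of its symbol. For $P_a$ and its derivative in $a$, note that $\dot a_n\to\dot a$ in $C^2$. Note also that $g_n\rightharpoonup g$ in $H^3$ implies $(\Delta^{(h_n)})^{-1}g_n\rightharpoonup(\Delta^{(0)})^{-1}g$, by the uniform bound and the uniqueness in Lemma \ref{lem:linear}. So $\dot X$ lies in the kernel at $h=0$, which contradicts Step 3.

Hence $D\cF(X_\star)$ is uniformly bounded below. Having index zero, it is invertible with a uniformly bounded inverse. Lemma \ref{lem:newton} completes the proof. \qed

\section{Vanishing viscosity and proof of Theorem \ref{thm:zeroth}}\label{sec:zeroth}

When $\nu=\eps$, inertia acts at scale $\sqrt\eps$. A mean field of size $\sqrt\eps$ gives waves of this length an Alfv\'en frequency of order one, and the periodic shear can excite them by parametric resonance. This instability is known in plasma physics \cite{Zaq}. A single plane wave does not interact with itself to leading order \cite{CC}, so its amplitude may be of order one. Short waves that alter the mean flow in this way appear in the formal theory of G\"ortler vortices \cite{HL}. We construct them by a bifurcation argument of Crandall--Rabinowitz type \cite{CR} that is uniform in $h$.

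\subsection{The equations}
We use \eqref{eq:phase} for functions of $(z,\theta_1)$ only. Now $U=(a,0,1)$ with a scalar mean-free $a$, and $c\in\RR$. Set
\[
\nabla_a^\perp g=(a\partial_1g-h\partial_zg,\ 0,\ \partial_1g),\qquad \{\Psi,g\}=\partial_1\Psi\,\partial_zg-\partial_z\Psi\,\partial_1g .
\]
Direct computations give
\begin{equation}\label{eq:identities}
h^{-1}\nabla_a^\perp\Psi\cdot\nabla_ag=\{\Psi,g\},\qquad
\cD\nabla_a^\perp\Psi=\nabla_a^\perp\cD\Psi+\partial_1\Psi\,U',\qquad
\av{\{\Psi,g\}}=\av{g\,\partial_1\Psi}'.
\end{equation}
We look for a solution of the form
\[
u=U+\delta w,\qquad B=h\beta e_1+\delta b,\qquad w=\nabla_a^\perp\Psi,\qquad b=\nabla_a^\perp\Phi,
\]
where $\delta,\beta>0$, $\Pi\Psi=0$, and $\Phi$ has mean zero. The flux function of $B$ is $h(\delta\Phi-\beta x_3)$. By \eqref{eq:identities} and the Helmholtz decomposition, \eqref{MHD} holds with $\nu=\eps=\eta h^2$ and $f=(\cos x_3,0,0)$, provided that
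\begin{align}
(\cD-\eta\Delta_a)\Phi-\beta\partial_1\Psi+\delta\{\Psi,\Phi\}&=0,\label{eq:z1}\\
(\cD-\eta\Delta_a)\Psi-\beta\partial_1\Phi+\nabla_a^\perp\cdot\Delta_a^{-1}(1-\Pi)\big(2\partial_1\Psi\,U'+\delta\{\Psi,w\}-\delta\{\Phi,b\}\big)&=0,\label{eq:z2}\\
a-\eta h^2a'-\sin z+\delta^2\av{w_3w_1-b_3b_1}&=\text{const}.\label{eq:z3}
\end{align}
The first line is the induction equation, and the second is the oscillating part of the momentum equation. The third is the horizontal mean of the momentum equation; its vertical mean determines the mean pressure. No negative power of $h$ appears.

\subsection{A neutral wave}
Let $h=\delta=0$. Then $a=\sin z$ and $\Delta_a=\varrho\,\partial_1^2$, where $\varrho=1+\sin^2z$. On the mode $\e^{in\theta_1}$ with $n\ne0$, equations \eqref{eq:z1}--\eqref{eq:z2} read
\begin{equation}\label{eq:ode}
\Phi'+(inc+\eta n^2\varrho)\Phi=in\beta\Psi,\qquad
\Psi'+(inc+\eta n^2\varrho+\varrho'/\varrho)\Psi=in\beta\Phi .
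\end{equation}
The substitution $\Phi=y\exp(-incz-\eta n^2\int_0^z\varrho)$ reduces this system to Hill's equation
\begin{equation}\label{eq:hill}
(\varrho y')'+\omega^2\varrho\,y=0,\qquad \omega=|n|\beta .
\end{equation}
Let $\e^{\mu(\omega)}\ge1$ be the spectral radius of its monodromy over $[0,2\pi]$. This monodromy is the square of a matrix in $SL_2(\RR)$, since $\varrho$ is $\pi$-periodic. Wherever $\mu>0$, its eigenvalues are therefore $\e^{\pm\mu}$, and $\mu$ is analytic.

\begin{lemma}\label{lem:hill}
There exists $\beta_\star>0$ with $\mu(\beta_\star)>0$, $\mu'(\beta_\star)>0$, and $\mu(n\beta_\star)<n^2\mu(\beta_\star)$ for all $n\ge2$.
\end{lemma}

\begin{proof}
The function $Y=\sqrt\varrho\,y$ solves $-Y''+qY=\omega^2Y$, with $q=(\sqrt\varrho)''/\sqrt\varrho$. The spectrum of $-\partial_z^2+q$ on $L^2(\RR)$ starts at $0$, because $\sqrt\varrho$ is a positive periodic solution. It consists of the values $\omega^2$ with $\mu(\omega)=0$. In particular, $\mu$ vanishes near $0$.

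The potential $q$ is not constant. Indeed, $\int q\sqrt\varrho=0$, and $q=0$ would make $\varrho$ constant. Borg's theorem \cite{Borg} states that a real continuous periodic potential whose spectrum is a half-line is constant. Hence $\mu\not\equiv0$.

Gr\"onwall's inequality for $|y'|^2+\omega^2|y|^2$ shows that $\mu$ is bounded. So the continuous function $\mu(\omega)/\omega^2$ has a positive maximum, and a largest maximizer $\beta_\star$. Then $\mu'(\beta_\star)=2\mu(\beta_\star)/\beta_\star>0$, and the strict inequalities hold because $n\beta_\star$ is not a maximizer.
\end{proof}

Since $\int_0^{2\pi}\varrho=3\pi$, we set $\eta_\star=\mu(\beta_\star)/3\pi$. At $(\eta,\beta,c)=(\eta_\star,\beta_\star,0)$, system \eqref{eq:ode} has no nonzero periodic solution for $|n|\ge2$. For $n=1$ and $\eta=\eta_\star$, it has the simple Floquet multiplier
\begin{equation}\label{eq:mult}
\exp\big(\mu(\beta)-\mu(\beta_\star)-2\pi ic\big),
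\end{equation}
which equals $1$ at $(\beta_\star,0)$. The real periodic solutions of \eqref{eq:z1}--\eqref{eq:z2} at these parameters thus form a two-dimensional space $\mathcal N$. Fix a nonzero element $(\Phi_\star,\Psi_\star)$ of $\mathcal N$. By \eqref{eq:ode}, neither component vanishes identically.

\subsection{Proof of Theorem \ref{thm:zeroth}}\

\medskip
\emph{Step 1: the functional setting.} The unknown is $X=(\Phi,\Psi,a,\beta,c)$, close to $X_\star=(\Phi_\star,\Psi_\star,\sin z,\beta_\star,0)$. We use the norm
\[
\|X\|=\sum_{j=0}^1\Big(\|\nabla_0^j(\Phi,\Psi)\|_4+\|\nabla_0^{j+2}(\Phi,\Psi)\|_3\Big)+\|a\|_4+h^2\|a\|_5+|\beta|+|c| .
\]
Define $\cG_\delta(X)$ by the following components:
\begin{itemize}
\item the left-hand sides of \eqref{eq:z1} and \eqref{eq:z2}, in the norm $\|g\|_3+\|\nabla_0g\|_3$; the first has mean zero and the second lies in the kernel of $\Pi$;
\item the left-hand side of \eqref{eq:z3} minus its mean, in $H^4(\TT)$;
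\item the $L^2$-orthogonal projection of $(\Phi-\Phi_\star,\Psi-\Psi_\star)$ onto $\mathcal N$.
\end{itemize}
On bounded sets, $w$ and $b$ are bounded in $H^4$. The bracket maps $H^4\times H^4$ into $H^3$, and $\nabla_0$ obeys the Leibniz rule on it. In $\nabla_0\Delta_ag$, the second derivative of $a$ occurs only as $h^2a''$. As in Section \ref{sec:lift}, it follows that $\cG_\delta$ is uniformly $C^2$ near $X_\star$, and that
\begin{equation}\label{eq:Gsmall}
\cG_\delta(X_\star)=O(h+\delta+|\eta-\eta_\star|),\qquad D\cG_\delta(X_\star)=D\cG_0(X_\star)+O(\delta).
\end{equation}

\medskip
\emph{Step 2: uniform invertibility.} Apply Lemma \ref{lem:linear} to $g$ and, using \eqref{eq:comm}, to $\nabla_ag$. This shows that $\cD-\eta\Delta_a$ is a uniform isomorphism for the present norms. So is $1-\eta h^2\partial_z$, and for $\delta=0$ equation \eqref{eq:z3} involves $a$ alone. The other terms in $(\dot\Phi,\dot\Psi)$ are controlled by $\sum_{j\le2}\|\nabla_0^j(\dot\Phi,\dot\Psi)\|_3$. By the interpolation that led to \eqref{eq:apriori}, $D\cG_0(X_\star)$ is Fredholm of index zero and
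\[
\|\dot X\|\lesssim\|D\cG_0(X_\star)\dot X\|+\|(\dot\Phi,\dot\Psi)\|_0+|\dot\beta|+|\dot c| .
\]

Let $\dot X$ lie in the kernel for $(h,\eta)=(0,\eta_\star)$. Then $\dot a=0$ by \eqref{eq:z3}. On the mode $n=1$ we have a periodic solution of \eqref{eq:ode} linearized in $(\Phi,\Psi,\beta,c)$. Pairing with the left eigenvector of the monodromy shows that the variation of \eqref{eq:mult} vanishes:
\[
\mu'(\beta_\star)\dot\beta-2\pi i\dot c=0 .
\]
Hence $\dot\beta=\dot c=0$. Then $(\dot\Phi,\dot\Psi)$ belongs to $\mathcal N$ and is orthogonal to it, so $\dot X=0$. The compactness argument of Step 4 in the proof of Proposition \ref{prop:main} now bounds $D\cG_0(X_\star)^{-1}$ uniformly, for $(h,\eta)$ near $(0,\eta_\star)$.

\medskip
\emph{Step 3: conclusion.} Fix a small $r>0$, and then a small $\delta>0$. Let $N$ be the integer nearest to $\sqrt{\eta_\star/\eps}$. By \eqref{eq:Gsmall} and Lemma \ref{lem:newton}, for all small $\eps$ the map $\cG_\delta$ has a zero within distance $r$ of $X_\star$. This gives a smooth solution of \eqref{MHD}, which becomes steady after the Galilean transformation with velocity $hc\,e_1$.

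The fields $u$ and $B$ are uniformly bounded, and the mean of $B$ is $h\beta e_1=O(\sqrt\eps)$. Up to errors $O(h)$ in $L^\infty$,
\[
B=\delta b,\qquad \sqrt\eps\,\nabla_xB=\delta\sqrt\eta\,\nabla_ab,\qquad \sqrt\nu\,\nabla_xu=\delta\sqrt\eta\,\nabla_aw .
\]
The functions $b$, $\nabla_ab$ and $\nabla_aw$ lie within $C(r+h)$ of their nonzero values at $X_\star$ and $h=0$. For functions of $(z,\theta_1)$, the mean in $x$ equals the mean in $(z,\theta_1)$. Since $r$ is small and $\delta$ is independent of $\eps$, the three lower bounds follow. \qed

\appendix

\section{Two perturbation lemmas}

We record two standard facts in the form in which they were used.

\begin{lemma}\label{lem:persist}
Let $\cP_n$ and $\cP$ be as in Definition \ref{def:self}, and let $b$ be a nondegenerate relative fixed point of $\cP$. Assume that $\cP_n\to\cP$ in $C^1$ near $b$, as maps from $\cH$ into $H^7$. Then $\cP_n$ has a nondegenerate relative fixed point for large $n$.
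\end{lemma}

\begin{proof}
Let $\cT$ be the span of the fields $\partial_jb$, and let $\cT'$ be a closed complement. The map $(b',\xi')\mapsto\tau_{\xi'}\cP(b')-b'$ is $C^1$ from a neighbourhood of $(b,\xi)$ in $(b+\cT')\times\RR^3$ into $\cH$. Its derivative at $(b,\xi)$ is
\begin{equation}\label{eq:bordered}
\cT'\times\RR^3\ni(\dot b,\dot\xi)\mapsto(L-I)\dot b+\dot\xi\cdot\nabla b\in\cH .
\end{equation}
This operator is Fredholm of index zero. It is injective exactly when the $\partial_jb$ are independent and $(L-I)\dot b\in\cT$ implies $\dot b\in\cT$. So it is invertible exactly when $b$ is nondegenerate.

The corresponding maps for $\cP_n$ converge in $C^1$. By the inverse function theorem they have zeros $(b_n,\xi_n)\to(b,\xi)$, at which their derivatives are invertible. Since $b_n=\tau_{\xi_n}\cP_n(b_n)\to b$ in $H^7$, the space $\cT'$ is also a complement of the span of the $\partial_jb_n$. Hence $b_n$ is nondegenerate.
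\end{proof}

\begin{lemma}\label{lem:newton}
Let $\cF$ be a $C^2$ map between Banach spaces. Assume that $\|D\cF(X_\star)^{-1}\|\le C$, and that $\|D^2\cF\|\le C$ on the closed ball of radius $r\le1/(2C^2)$ around $X_\star$. If $\|\cF(X_\star)\|\le r/(2C)$, then $\cF$ has a zero in this ball.
\end{lemma}

\begin{proof}
The map $X\mapsto X-D\cF(X_\star)^{-1}\cF(X)$ has Lipschitz constant at most $C^2r\le1/2$ on the ball, and it moves $X_\star$ by at most $r/2$. It is therefore a contraction of the ball into itself.
\end{proof}

\end{document}
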